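\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\med}{\operatorname{med}}
\newcommand{\op}{\operatorname{op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hit}{\textsc{Hit}}

\begin{document}
\title{Linear Exchange Markets with Transaction Costs\\ Have Quasi-Polynomial Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Equilibria of linear markets can be computed in polynomial time when buyers pay per-unit transaction costs, and also when buyers earn income from goods that they own. We show that the two features together make the problem harder, even if the buyers own at most one percent of each good.

Let $N$ be the bit length of the market and of the accuracy $\epsilon$. Assume subexponentially secure indistinguishability obfuscation and injective pseudorandom generators, and the randomized Exponential Time Hypothesis. We prove that no algorithm finds an $\epsilon$-approximate equilibrium in time $N^{o(\log N)}$. The bound is tight, since time $N^{O(\log N)}$ suffices unconditionally. The same two bounds hold for explicit systems of equations built from minimum, maximum and affine forms with non-negative coefficients.
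\end{abstract}

\section{Introduction}

What a buyer pays for a good is often more than what its owner receives. Chakraborty, Devanur and Karande \cite{CDK} model the difference by a {\em transaction cost}: buyer $i$ pays $p_j+c_{ij}$ for each unit of good $j$. The markets closest to theirs are all computationally easy.
\begin{itemize}
\item Linear utilities with transaction costs and fixed budgets. The equilibrium is the optimum of a convex program \cite{CDK}.
\item Linear utilities with endowments and no transaction costs. An equilibrium can be found in polynomial time \cite{Jain}, and even in strongly polynomial time \cite{GV}.
\item Exchange markets with weak gross substitutes, in which raising one price never lowers the demand for another good. Under mild conditions, an approximate equilibrium can be found in time polynomial in the input size and $\log(1/\epsilon)$ \cite{CPV,BGH}.
\end{itemize}
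In a linear market with both endowments and transaction costs, the goods are still gross substitutes, so one would expect a polynomial time algorithm again. This case is set aside in \cite{CDK} because transaction costs drain money from the economy. The same drain breaks the usual potential function, the total unspent money. We show that the difficulty is inherent. Under cryptographic assumptions no polynomial time algorithm exists, and we determine the running time up to a constant factor in the exponent.

\subsection*{The Exchange Model with Transaction Costs}

There are $m$ divisible goods, each in unit supply. Trader $i$ has money $B_i>0$ and owns a share $w_{ij}\ge0$ of good $j$. Her utility is $\sum_j u_{ij}x_{ij}$, where the $u_{ij}\ge 0$ are not all zero, and her transaction costs are $c_{ij}\ge0$. We assume $\sum_i w_{ij}<1$. As in Fisher's model, the rest of each good belongs to a seller who wants only money. At prices $p$ the income of trader $i$ is
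\[ I_i(p)=B_i+\sum_j w_{ij}p_j . \]
Setting $w=0$ gives the model of \cite{CDK}. Setting $c=0$ gives a linear Arrow--Debreu market in which money is one of the goods.

\medskip
\noindent\textbf{Characterization of Market Equilibrium}: The best {\em bang-per-buck} of trader $i$ is $\alpha_i=\max\{u_{ij}/(p_j+c_{ij}):u_{ij}>0\}$, and we require it to be finite. Prices $p\ge0$ and allocations $x\ge0$ form an {\em $\epsilon$-approximate equilibrium} if, for all $i$ and $j$,
\begin{align}
&\textstyle\sum_j (p_j+c_{ij})x_{ij}=I_i(p), \label{budget}\\
&\textstyle\sum_i x_{ij}\le 1, \label{supply}\\
&p_j>\epsilon\ \Rightarrow\ \textstyle\sum_i x_{ij}\ge 1/(1+\epsilon), \label{clear}\\
&x_{ij}>0\ \Rightarrow\ u_{ij}\ge\alpha_i(p_j+c_{ij})/(1+\epsilon). \label{bang}
\end{align}
These are the conditions of \cite{CDK}, with incomes in place of budgets. The case $\epsilon=0$ is exact equilibrium. An input consists of a market with rational data and a rational $\epsilon\in(0,1]$, all written in binary. We denote its length by $N$.

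\subsection*{Our Results and Methods}

Our main result (Theorem \ref{thm:main}) is that a market of size $2^{O(\sqrt{\log T})}\lambda^{O(1)}$ can carry out $T$ steps of any computation whose steps can be performed, and whose intermediate states can be recognized, by circuits of size $\lambda$. Every approximate equilibrium of this market reveals the final state. Under the assumptions in the abstract, this rules out running time $N^{o(\log N)}$ (Corollary \ref{cor:hard}). To show that the bound cannot be improved, Appendix \ref{app:alg} gives a deterministic algorithm with running time $N^{O(\log N)}$. In particular the problem is not PPAD-hard, unless all of PPAD can be solved in quasi-polynomial time.

The reduction passes through a problem of independent interest. Write $[y]=\min(1,\max(0,y))$. A {\em monotone min-max system} is a list of equations
\begin{equation}\label{system}
y_e=\op_e\big([L_e(y)],[L'_e(y)]\big),\qquad e=1,\dots,d,
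\end{equation}
where $\op_e$ is $\min$ or $\max$, and $L_e,L'_e$ are rational affine forms with non-negative coefficients and arbitrary constant terms. A solution exists by Tarski's fixed point theorem. Both of our bounds hold for finding one.

Hardness proofs for markets usually build a negation gate, in which a rise in one price causes a fall in another. Gross substitutes offer no such gate. We get around this in three steps.

\vspace{1mm}
\noindent - One real variable can hold $\ell$ checkpoints of a computation in its digits. It is pushed up or down according to its first wrong checkpoint, and the correct value of that checkpoint comes from six recursive copies of the construction. Thus a factor of six in the number of variables buys a factor of $\ell$ in the length of the computation.

\vspace{1mm}
\noindent - Negation is needed only to read the digits of a variable, and we arrange that no equation reads any digits except those of its own variable. Such negations can be removed by adding a large multiple of that variable to every wire.

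\vspace{1mm}
\noindent - A buyer with a very large transaction cost buys an almost fixed quantity, whatever the price. If she takes nearly all of a good, its price becomes very sensitive to the income of the remaining buyer. This gives affine forms with arbitrarily large coefficients. Choice among goods gives minimum and maximum.

\subsection*{Related Work}

General equilibrium with costly transactions goes back to Foley \cite{Foley} and Hahn \cite{Hahn}. Codenotti, Rademacher and Varadarajan \cite{CRV} study computation in exchange markets with taxes. The PPAD-hardness results of \cite{CDDT,CPY} concern non-linear utilities that violate gross substitutability.

Etessami, Papadimitriou, Rubinstein and Yannakakis \cite{EPRY} relate equilibrium computation to finding Tarski fixed points of monotone maps on $\{1,\dots,n\}^d$. Recent work \cite{CGLRY,LW,Zol} proves strong query lower bounds for this problem, reaching $(\log n)^{\Omega(\log d)}$ for fixed $d$. The principle that a constant factor in the dimension buys one more nested search is theirs. The closest result to ours is that of Batziou, Fearnley, Hollender and Savani \cite{BFHS}, who rule out polynomial time for Tarski fixed points under cryptographic assumptions. In their problem the monotone map is given by a general Boolean circuit. A lower bound for such maps does not transfer automatically to \eqref{system}, where every single operation must be monotone, or to a market described by its utilities and costs.

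Indeed, neighbouring problems are easy. Besting, Hoefer and Huth \cite{BHH} find Tarski fixed points of financial networks with monotone piecewise linear payments in polynomial time. Fixed points of contractions in the maximum norm, which capture simple stochastic games, were found first in quasi-polynomial time \cite{SF}, and can now be found in polynomial time by an algorithm of OpenAI, as explained by Fearnley \cite{Fea}. This covers \eqref{system} when the coefficients of each form sum to less than one. Our lower bound shows that this condition cannot simply be dropped.

We borrow several tools. Verifiable lines and their construction from obfuscation come from \cite{AKV,BPR}. Reading bits with piecewise linear gates is as in \cite{DGP}, and rounding to an exact solution is as in \cite{EY}. Carrying each wire together with its negative is the standard dual-rail device of circuit complexity. The algorithm in Appendix \ref{app:alg} recurses on two systems of weights and measures progress by their product. We take this idea from OpenAI's quasi-polynomial algorithm for mean-payoff games \cite{OAI}; a recursion on two size bounds appears earlier in \cite{Parys}.

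\subsection*{Extensions and Open Problems}

The seller plays no role in the lower bound. One can give all her shares to a new trader who values only a new good with a very large transaction cost. The proof is unchanged, so hardness also holds when the traders own everything.

Under our assumptions, no efficiently computable price adjustment process, distributed or not, converges in $\mathrm{poly}(N)$ rounds on all these markets. The question in \cite{CDK} about fast t\^atonnement concerns the case $w=0$, which we do not address.

The hard markets use exponentially large numbers and an exponentially small $\epsilon$. Something of this kind is necessary, because the market can be solved in pseudo-polynomial time (Appendix \ref{app:alg}). We do not know whether hardness persists when the market data are small and only $\epsilon$ has many bits. It would also be interesting to weaken the assumptions. Theorem \ref{thm:main} is unconditional and tolerates false certificates, so it also applies to the relaxed lines of \cite{CHKPRR}.

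\medskip
\noindent\textbf{Outline}: Section \ref{sec:red} describes the reduction, and Section \ref{sec:analysis} proves its correctness and bounds its size. Appendix \ref{app:alg} gives the matching algorithm. Appendix \ref{app:crypto} contains the cryptographic step.

\section{Reduction}\label{sec:red}

We identify $k$-bit strings with integers in $[0,2^k)$. A {\em line} of length $T\ge2$ consists of a $k$-bit string $v_0$, a successor circuit $S$ and a verifier circuit $V$. Its vertices are $v_0$ and $v_{i+1}=S(i,v_i)$ for $0\le i<T$, and we require $V(i,v_i)=1$ for $0\le i\le T$. Its {\em size} $\lambda$ is the length of its description, with $T$ in binary. A {\em forgery} is a pair $(i,s)$ with $V(i,s)=1$ and $s\ne v_i$. Finding $v_T$ on a line without forgeries is the Sink-of-Verifiable-Line problem.

\begin{theorem}\label{thm:main}
Given a line of size $\lambda$ and length $T$, one can construct a market and a number $\epsilon>0$ in time $2^{O(\sqrt{\log T})}\lambda^{O(1)}$ with the following property. From any rational $\epsilon$-approximate equilibrium one can compute, in polynomial time, a list of pairs that contains $(T,v_T)$ or a forgery. Each trader values at most three goods, and the traders together own at most $1/100$ of each good.
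\end{theorem}

\begin{corollary}\label{cor:hard}
Assume that subexponentially secure indistinguishability obfuscation and subexponentially secure injective pseudorandom generators exist. If approximate equilibria can be computed in randomized polynomial time, then 3SAT on $n$ variables can be decided in randomized time $2^{O(\sqrt n)}$. If they can be computed in randomized time $N^{o(\log N)}$, then 3SAT can be decided in randomized time $2^{o(n)}$, contrary to the randomized Exponential Time Hypothesis. The same statements hold for solving monotone min-max systems.
\end{corollary}
\begin{proof} See Appendix \ref{app:crypto}. \end{proof}

\subsubsection*{Overview}

We arrange real variables in a tree. Each variable receives from its parent a vertex of the line, and searches for the number whose digits are a sequence of evenly spaced later vertices. The parent needs only the last of these. It cannot cut off the leading digits, since that is not a monotone operation. So a second child searches for the negative of the leading digits, and the parent cancels them by addition.

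The parent moves continuously, and its children are unreliable while it passes from one request to the next. We therefore use three pairs of children, one for each residue modulo three, and listen to a pair only when the parent is close to an integer of that residue.

We present the reduction in three parts: a) the tree of searches, b) removal of negations and c) construction of the market.

\medskip
\noindent\textbf{Notation}: Let $r=\lceil\sqrt{\log_2T}\,\rceil$, $\ell=2^r$ and $H=8\cdot2^{k\ell}$. Repeating the last vertex if necessary, we assume $T=\ell^r$. We write $\langle s_1,\dots,s_j\rangle$ for the integer with digits $s_1,\dots,s_j$ in base $2^k$, most significant first. For $a\le b$ let $\med(a,y,b)=\min(\max(a,y),b)$.

\subsubsection*{The tree of searches}

The tree has depth $r-1$. Each internal node has a {\em long} child and a {\em short} child for each {\em phase} $\pi\in\{0,1,2\}$. The root counts as long. A node $a$ at depth $q$ has a stride $\Lambda_a=\ell^{r-1-q}$, a number of digits $\ell_a$ and a sign $\rho_a$. We put $\ell_a=\ell$ for long nodes and $\ell_a=\ell-1$ for short nodes. The root has sign $+1$. A long child has the sign of its parent, and a short child has the opposite sign.

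For each node $a$ and integer $z$ we define a {\em center}, a {\em task}, a {\em request} and a {\em guess} $g_a(z)$, starting from the root.
\begin{enumerate}
\item If $a$ is the root, the center is $0$ and the task is $(0,v_0)$. If $a$ is a child of $b$ of phase $\pi$, let $\hat z$ be the integer congruent to $\pi$ modulo $3$ that is closest to $z/H$, with ties broken downwards. The center is $H\hat z$, and the task is the request of $(b,\hat z)$.
\item Let $(i,s_0)$ be the task and let $h=\rho_a\cdot(z-\text{center})$. If $h<0$, the request is $(i,s_0)$ and the guess is $-1$. If $h\ge2^{k\ell_a}$, the request is $(i,s_0)$ and the guess is $2^k$.
\item Otherwise write $h=\langle s_1,\dots,s_{\ell_a}\rangle$. The pairs $(i+j\Lambda_a,s_j)$ for $1\le j\le\ell_a$ are the {\em claims} of $(a,z)$. Let $j$ be the position of the first claim that $V$ rejects, or $j=\ell_a$ if there is none. The request is $(i+(j-1)\Lambda_a,s_{j-1})$ and the guess is $s_j$.
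\end{enumerate}
By induction the index of a task is at most $T-\ell\Lambda_a$, so all indices lie in $[0,T]$. Observe that these objects depend only on $a$ and $z$. Define
\[
E_a(z)=z-\rho_a g_a(z)+
\begin{cases}
-(1+2^k)Hz & \text{if $a$ is internal},\\
\rho_a\, S(\text{request of }(a,z)) & \text{if $a$ is a leaf}.
\end{cases}
\]

Say that an integer $z$ is {\em near} a real number $t$ if $|t-z|<5/8$. Let
\[ \omega_\pi(t)=\max\big(0,\ 5/8-\dist(t,3\Z+\pi)\big). \]
Let $e_{a,\pi}$ be any real function with $e_{a,\pi}(t)=E_a(z)-t$ whenever $z\in3\Z+\pi$ is near $t$.

Each node $a$ has one real variable $t_a$. If $a'$ and $a''$ are its long and short children of phase $\pi$, let $Y_{a,\pi}=t_{a'}+2^kt_{a''}$. For a leaf let $Y_{a,\pi}=0$. The {\em drift} of $a$ is
\[ D_a=\sum_{\pi=0}^2\med\big(-\omega_\pi(t_a),\ Y_{a,\pi}+e_{a,\pi}(t_a),\ \omega_\pi(t_a)\big). \]
The {\em window} $[\mathit{lo}_a,\mathit{hi}_a]$ is $[0,H/8]$ for the root, and $[Ht_b-3H/4,\ Ht_b+3H/4]$ for a child of $b$. For a constant $K>0$ to be chosen, we impose the equations
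\begin{equation}\label{tree}
t_a=\med\Big(\mathit{lo}_a,\ t_a+\frac{D_a}{3K},\ \mathit{hi}_a\Big)\qquad\text{for all nodes }a.
\end{equation}

\begin{lemma}\label{lem:tree}
Let $t$ solve \eqref{tree}. List the claims of all $(a,z)$ with $z$ near $t_a$. The list contains $(T,v_T)$ or a forgery.
\end{lemma}
\begin{proof} See Section \ref{sec:analysis}. \end{proof}

\subsubsection*{Removal of negations}

The drift $D_a$ depends on the children of $a$ only through sums, positive multiples, minima and maxima. All the Boolean computation sits in the functions $e_{a,\pi}$, whose argument is $t_a$ itself. This is what makes the next lemma possible.

\begin{lemma}\label{lem:mono}
One can choose $K$ and the functions $e_{a,\pi}$, and construct a monotone min-max system in time $6^r(\ell\lambda)^{O(1)}$, so that every solution of the system gives a solution of \eqref{tree} after a known affine rescaling of some of its variables.
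\end{lemma}
\begin{proof} See Section \ref{sec:analysis}. \end{proof}

The market will solve the system only approximately. Call $y\in\mathbb{R}^d$ a {\em $\delta$-solution} if the two sides of each equation in \eqref{system} differ by at most $\delta$.

\begin{lemma}\label{lem:round}
Given a monotone min-max system, one can compute in polynomial time a rational $\delta\in(0,1)$ such that any rational $\delta$-solution can be turned into an exact solution in polynomial time.
\end{lemma}
\begin{proof}
Given $y$, record which argument attains each minimum and maximum at $y$, including those inside $[\,\cdot\,]$. These choices define a closed polyhedron that contains $y$ and on which all right-hand sides are affine. Minimizing the largest error over this polyhedron is a linear program. Its size is polynomial in that of the system and does not depend on the length of $y$. Hence its optimum is either zero or at least $2^{-q}$, for a known polynomial $q$ in the size of the system. Take $\delta=2^{-q-1}$ and solve the program.
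\end{proof}

\subsubsection*{Construction of the market}

Fix a system \eqref{system} and a rational $\delta\in(0,1)$. Let $M_1$ be $2$ plus the sum of the absolute values of all coefficients and constant terms in the system. Put
\[
\tau=\frac{\delta}{3200M_1^2},\qquad M_2=2+\frac1\tau,\qquad C=\frac{800M_2^2}{\delta},\qquad \epsilon=\frac1{6C^2}.
\]
Utilities and shares not mentioned below are $0$, and transaction costs not mentioned are $1$. There is one {\em outside good}, numbered $0$.

Let $L$ be an affine form in the prices with non-negative coefficients, and let $M$ be a parameter. Put $\eta=1/(100M)$. A good $j$ {\em follows $L$ with parameter $M$} if it comes with these two traders.
\begin{itemize}
\item[]\textbf{Reader} - She values only $j$, with utility $1$ and transaction cost $M$. She has money $\eta(M+L(0))$. Her share of each good is $\eta$ times the coefficient of its price in $L$. Her income is thus $\eta(M+L(p))$.
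\item[]\textbf{Bulk buyer} - She has money $(1-\eta)C$. For good $j$ her utility is $C+1$ and her transaction cost is $C$. For the outside good both are $6dC$.
\end{itemize}

For each equation $e$ we create four goods.
\begin{itemize}
\item Two {\em input goods} follow $L_e$ and $L'_e$ with parameter $M_1$. In these forms, each variable is replaced by the price of its state good, defined below.
\item A {\em comparison good} $o$ is valued by one or two {\em choosers}. A chooser has money $4\tau$, and her utility and transaction cost for $o$ are both $\tau$. If $\op_e=\min$, there is one chooser, who also values both input goods. If $\op_e=\max$, there are two, each of whom also values a different one of the input goods. For these input goods the utility and the transaction cost are both $1$.
\item The {\em state good} of $y_e$ follows $p_o/\tau$ with parameter $M_2$.
\end{itemize}
Only readers own goods. By the choice of $M_1$ and $M_2$, their money is positive and they own at most $1/100$ of each good in total.

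\begin{lemma}\label{lem:market}
In every $\epsilon$-approximate equilibrium, the prices of the state goods form a $\delta$-solution of \eqref{system}.
\end{lemma}
\begin{proof} See Section \ref{sec:analysis}. \end{proof}

\section{Analysis}\label{sec:analysis}

\subsection*{Correctness of the Reduction}

\noindent\textbf{Proof of Lemma \ref{lem:tree}:}
Assume that the list has no forgery. Call the root {\em live}. Call a child of phase $\pi$ of a live node $b$ live if some $z\in3\Z+\pi$ is near $t_b$. This $z$ is unique.

Let $a$ be such a child. Since $t_a$ lies in its window, $|t_a-Hz|<3H/4+5H/8=11H/8$. Every integer $z'$ near $t_a$ therefore has $|z'/H-z|<3/2$. So the center of $(a,z')$ is $Hz$, and its task is the request of $(b,z)$. We may thus speak of the center and the task of a live node. The request of $(b,z)$ is either the task of $b$ or an accepted claim on the list. By induction from the root, the task of every live node has the form $(i,v_i)$.

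For a live node $a$ with task $(i,v_i)$, define its {\em target} by
\[
t_a^*=\text{center}+\rho_ah^*,\qquad h^*=\langle v_{i+\Lambda_a},v_{i+2\Lambda_a},\dots,v_{i+\ell_a\Lambda_a}\rangle .
\]
Since $0\le h^*<H/8$, the target lies in the window. This is clear for the root, and for a child of $b$ we have $|t_a^*-Ht_b|<H/8+5H/8$. We prove by induction from the leaves that $t_a=t_a^*$ for every live $a$.

Let $z\in3\Z+\pi$ be near $t_a$. As above, the request of $(a,z)$ has the form $(i',v_{i'})$. We claim that
\begin{equation}\label{signal}
Y_{a,\pi}+e_{a,\pi}(t_a)=\rho_a\big(v_{i'+\Lambda_a}-g_a(z)\big)+(z-t_a).
\end{equation}
For a leaf this holds by definition, as $\Lambda_a=1$. Otherwise both children of phase $\pi$ are live, with center $Hz$ and task $(i',v_{i'})$, and they are at their targets. They have opposite signs, so their first $\ell-1$ digits cancel in $Y_{a,\pi}$. What remains is $Y_{a,\pi}=(1+2^k)Hz+\rho_av_{i'+\Lambda_a}$, which gives \eqref{signal}.

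Let $h$ be as in the definition of the guess of $(a,z)$. The integer $v_{i'+\Lambda_a}-g_a(z)$ has the same sign as $h^*-h$, as the following three cases show.
\begin{itemize}
\item If $h$ is out of range, this follows from the choice of the guesses $-1$ and $2^k$.
\item If claim $j$ is the first to be rejected, the earlier digits of $h$ are correct and digit $j$ is wrong. The integer is then the difference between the $j$-th digits of $h^*$ and $h$.
\item If no claim is rejected, then $h=h^*$ and the integer is zero.
\end{itemize}
So the first term on the right of \eqref{signal} is an integer with the sign of $t_a^*-z$. Since $|z-t_a|<1$ and $t_a^*$ is an integer, the whole right side has the sign of $t_a^*-t_a$. This includes the case $z=t_a^*$.

A phase with no integer near $t_a$ contributes zero to $D_a$. Every other phase has $\omega_\pi(t_a)>0$, and there is at least one such phase. Hence $D_a$ has the sign of $t_a^*-t_a$. If $t_a<t_a^*$, then $D_a>0$ and \eqref{tree} forces $t_a=\mathit{hi}_a\ge t_a^*$, a contradiction. The case $t_a>t_a^*$ is symmetric.

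In particular the root is at its target, whose last claim is $(T,v_T)$. \qed

\medskip
\noindent\textbf{Proof of Lemma \ref{lem:mono}:}
A {\em linear circuit} has gates for rational constants, addition, multiplication by a rational constant, minimum and maximum. It is {\em monotone} if all its multipliers are non-negative. Let $U=H^r$.

\textbf{Step 1: Linear circuits for $\omega_\pi$ and $e_{a,\pi}$ on $[-U,U]$.} Write $2U=2^q$ and put $\xi=(t-\pi)/3+U$, which lies in $[0,2^q-1]$. The map $\xi\mapsto|\xi-2^j|$ sends $[0,2^{j+1}]$ to $[0,2^j]$ and preserves the distance to $\Z$. Apply it for $j=q-1,\dots,0$ and then take $\min(\xi,1-\xi)$. This computes $\dist(t,3\Z+\pi)/3$, and hence $\omega_\pi(t)$, exactly.

Start again from $\xi=(t-\pi)/3+U$. For $j=q-1,\dots,0$, set
\[ \beta_j=\big[\,2(\xi-2^j)+3/2\,\big],\qquad \xi\leftarrow\xi-2^j\beta_j. \]
Suppose $z\in3\Z+\pi$ is near $t$. Then the initial $\xi$ is within $1/4$ of the integer $(z-\pi)/3+U$, and by induction the $\beta_j$ are exactly the bits of this integer. The integer $E_a(z)$ can be computed from these bits by a Boolean circuit of size $(\ell\lambda)^{O(1)}$, which evaluates $V$ at most $r\ell$ times. Simulate its gates by $\min$, $\max$ and $\beta\mapsto1-\beta$, assemble its output linearly, and subtract $t$. We take the result as $e_{a,\pi}$ on $[-U,U]$. Values outside this interval will not be used.

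\textbf{Step 2: Monotone circuits.} Consider any linear circuit with the single input $t$. For each gate $g$ we construct a number $K_g\ge0$ and two wires of a monotone circuit, carrying
\[ g^+=K_gt+g\qquad\text{and}\qquad g^-=K_gt-g. \]
For the input take $K_g=1$, with wires $2t$ and $0$. For a constant take $K_g=0$. For a sum, add the corresponding wires and the numbers $K_g$. To multiply by $\gamma$, multiply the wires and $K_g$ by $|\gamma|$, and exchange the two wires if $\gamma<0$.

We can always increase $K_g$ by adding a positive multiple of $t$ to both wires. So for $g=\max(g_1,g_2)$ we may assume $K_{g_1}=K_{g_2}$. Then $g^+=\max(g_1^+,g_2^+)$ and $g^-=\min(g_1^-,g_2^-)$. A minimum is treated in the same way. The numbers $K_g$ have bit length polynomial in the size of the circuit.

Apply this to the circuits of Step 1, and raise the numbers at all their outputs to a common $K>0$. Then
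\[
t_a+\frac{D_a}{3K}=\frac1{3K}\sum_{\pi=0}^2\med\Big(Kt_a-\omega_\pi(t_a),\ \ Y_{a,\pi}+\big(Kt_a+e_{a,\pi}(t_a)\big),\ \ Kt_a+\omega_\pi(t_a)\Big)
\]
is computed by a monotone circuit. So are the ends of the windows, and hence the right side of \eqref{tree}. Finally apply $\med(-U,\cdot,U)$ to each output.

At a fixed point of this circuit the final truncation has no effect. Indeed, by induction from the root, every point of the window of a node at depth $j$ has absolute value at most $H^{j+1}-1<U$. So every fixed point solves \eqref{tree}.

\textbf{Step 3: The system.} Compute a number $W\ge U$ of polynomial bit length that bounds the absolute value of every gate on inputs from $[-U,U]$. Represent each gate $g$ by the variable $y_g=(g+W)/(2W)$, and identify each input with the corresponding output. The rescaling keeps all coefficients non-negative. So each gate gives an equation of the form \eqref{system}, with $L_e=L'_e$ for an affine gate.

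In any solution, the last two gates of each output keep its value in $[-U,U]$. By induction along the circuit, none of the truncations $[\,\cdot\,]$ then changes a value. The outputs therefore form a fixed point of the circuit. The tree has at most $6^r$ nodes, which gives the time bound. \qed

\medskip
\noindent\textbf{Proof of Lemma \ref{lem:market}:}
All transaction costs are positive, so by \eqref{bang} no trader buys a good that she does not value.

\textbf{The bulk buyers.} There are $3d$ of them, each with money at most $C$. They can afford at most half of the outside good, so $p_0\le\epsilon$ by \eqref{clear}. Their bang-per-buck for this good lies in $[1/(1+\epsilon),1]$. Apply \eqref{bang} to the bulk buyer of good $j$. If she buys $j$, then $C+p_j\le(1+\epsilon)^2(C+1)$. If she buys the outside good, then $C+p_j\ge(C+1)/(1+\epsilon)$. As $3\epsilon(C+1)\le1/C$, we obtain:
\begin{itemize}
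\item[(a)] If $p_j>1+1/C$, she buys none of $j$.
\item[(b)] If $p_j<1-1/C$, she buys $(1-\eta)C/(C+p_j)\ge1-\eta-1/C$ units of $j$.
\item[(c)] She never buys more than $1-\eta$ units of $j$.
\end{itemize}

\textbf{All prices are at most $1+1/C$.} At most $8\tau$ is spent on a comparison good, so by \eqref{clear} its price is at most $\max(\epsilon,16\tau)\le1$. Suppose the largest price $P$ exceeds $1+1/C$. It then belongs to a good $j$ that follows some $L$ with some parameter $M$. We have $L(p)\le M+MP$ and $M\ge2$, so the reader buys at most $\eta(2M+MP)/(M+P)\le1/100$ units. The bulk buyer buys nothing, and the choosers buy at most $4\tau$ units. This contradicts \eqref{clear}.

\textbf{Goods that follow a form.} Let $j$ follow $L$ with parameter $M$. The choosers buy at most $\zeta$ units of $j$, where $\zeta=4\tau$ for an input good and $\zeta=0$ for a state good. We show that
\begin{equation}\label{follow}
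\big|\,p_j-[L(p)]\,\big|\le\Delta:=200M^2(1/C+\zeta).
\end{equation}
By \eqref{budget} the reader buys exactly
\[ \eta+\frac{\eta}{M+p_j}\,\big(L(p)-p_j\big) \]
units, and $(M+p_j)/\eta\le200M^2$.

If $p_j<1-1/C$, then (b) and \eqref{supply} give $L(p)\le p_j+\Delta$. Otherwise $1\le p_j+\Delta$. In both cases $[L(p)]\le p_j+\Delta$.

If $p_j>\epsilon$, at least $1-\epsilon$ units are sold. With (c) this gives $L(p)\ge p_j-200M^2(\epsilon+\zeta)\ge p_j-\Delta$, and we also know that $1\ge p_j-\Delta$. If $p_j\le\epsilon$, then $0\ge p_j-\Delta$. In both cases $[L(p)]\ge p_j-\Delta$. This proves \eqref{follow}.

\textbf{Comparison goods.} Let $o$ belong to equation $e$. Put $\xi=p_o/\tau$, and let $\mu\le2$ be the result of applying $\op_e$ to the prices of the two input goods. A chooser's bang-per-buck is $1/(1+\xi)$ for $o$, and $1/(1+p_j)$ for an input good $j$ that she values.

Some chooser values no input good with price below $\mu$. If $(1+\epsilon)(1+\xi)<1+\mu$, then by \eqref{bang} she buys only $o$. She gets $4/(1+\xi)>1$ units, contrary to \eqref{supply}. Hence $\xi\ge\mu-3\epsilon$.

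Every chooser values some input good with price at most $\mu$. If $1+\xi>(1+\epsilon)(1+\mu)$, nobody buys $o$, and \eqref{clear} gives $\xi\le\epsilon/\tau$. Otherwise $\xi\le\mu+3\epsilon$. Altogether $|\xi-\mu|\le\epsilon/\tau$.

\textbf{Adding the errors.} The operations $\min$, $\max$ and $[\,\cdot\,]$ do not increase errors, and the right side of \eqref{system} lies in $[0,1]$. So the error in equation $e$ is at most
\[
\frac{200M_2^2}{C}+\frac\epsilon\tau+\frac{200M_1^2}{C}+800M_1^2\tau .
\]
Each of the four terms is at most $\delta/4$. \qed

\subsection*{Running Time of the Reduction}

\noindent\textbf{Proof of Theorem \ref{thm:main}:}

\textbf{Constructing the market}: Lemma \ref{lem:mono} builds a system in time $6^r(2^r\lambda)^{O(1)}=2^{O(\sqrt{\log T})}\lambda^{O(1)}$. Take $\delta$ from Lemma \ref{lem:round}. If the system has $d$ equations, the market has $4d+1$ goods and at most $8d$ traders. All its numbers, and $\epsilon$, have bit length polynomial in the size of the system.

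\textbf{Reading the answer}: By Lemma \ref{lem:market}, an $\epsilon$-approximate equilibrium gives a $\delta$-solution. Lemma \ref{lem:round} makes it exact, and Lemma \ref{lem:mono} turns it into a solution of \eqref{tree}. The list of Lemma \ref{lem:tree} has at most $2\ell\cdot6^r$ entries and is computed in time polynomial in the size of the market. \qed

\appendix

\section{A matching algorithm}\label{app:alg}

Apart from the market data, the notation of this appendix is independent of Sections \ref{sec:red} and \ref{sec:analysis}. Let $B=\sum_iB_i$ and $\sigma=1-\max_j\sum_iw_{ij}>0$.

\begin{theorem}\label{thm:alg}
An $\epsilon$-approximate equilibrium exists and can be computed deterministically in time
\[ \Big(2+\log\frac{B+m}{\sigma\epsilon}\Big)^{O(\log 2m)}N^{O(1)}\ \le\ N^{O(\log N)}. \]
\end{theorem}

By Lemmas \ref{lem:round} and \ref{lem:market}, a monotone min-max system of bit length $N$ can then be solved exactly in time $N^{O(\log N)}$ as well.

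\subsection*{Prices on a grid}

For $u_{ij}>0$ let $q_{ij}=(p_j+c_{ij})/u_{ij}$. Let trader $i$ spend the fraction
\[ s_{ij}=\frac2\epsilon\max(0,\ 1-q_{ij}/\theta_i) \]
of her income on such a good $j$, where $\theta_i$ is the unique number that makes these fractions sum to one. It is rational and can be found by sorting. This allocation satisfies \eqref{budget}. It also satisfies \eqref{bang}, because $s_{ij}>0$ implies $q_{ij}<\theta_i\le\min_kq_{ik}/(1-\epsilon/2)\le(1+\epsilon)\min_kq_{ik}$. Both $\theta_i$ and $I_i$ are non-decreasing in every price. So the total demand $Z_j$ for good $j$ is non-decreasing in the prices of the other goods.

Put $R=(B+m)/\sigma$, $\bar I=B+5mR$, $\epsilon'=\min(\epsilon,\sigma)/2$, $h=\epsilon'\epsilon^3/(3\bar I)$ and $n=\lceil3R/h\rceil$. A point $v\in\{0,\dots,n\}^m$ stands for the prices $p_j=\epsilon+hv_j\le5R$, at which the total income is at most $\bar I$. Define
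\[
f_j(v)=\begin{cases}v_j+1&\text{if }Z_j>1\text{ and }v_j<n,\\ v_j-1&\text{if }Z_j<1-\epsilon'\text{ and }v_j>0,\\ v_j&\text{otherwise.}\end{cases}
\]
Raising $p_j$ by $h$ lowers $s_{ij}$ by at most $2h/\epsilon^2$, and lowers $1/(p_j+c_{ij})\le1/\epsilon$ by at most $h/\epsilon^2$. So it lowers $Z_j$ by at most $3\bar Ih/\epsilon^3=\epsilon'$. It follows that $f$ is monotone. Indeed, for $v\le v'$, the inequality $f_j(v)>f_j(v')$ would require $v'_j=v_j+1$, $Z_j(v)>1$ and $Z_j(v')<1-\epsilon'$.

At a fixed point of $f$, every good with $v_j>0$ has $Z_j\ge1-\epsilon'$, which gives \eqref{clear}. Since spending equals income,
\[ (1-\sigma/2)\Big(\sum_jp_j-m\Big)\le\sum_jp_jZ_j\le B+(1-\sigma)\sum_jp_j . \]
Thus $\sum_jp_j\le2R$, so no $v_j$ equals $n$, and \eqref{supply} holds. Every fixed point is therefore an $\epsilon$-approximate equilibrium. Iterating $f$ from $0$ finds one in at most $mn$ steps, which is pseudo-polynomial. We now speed this up.

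\subsection*{Hitting every trap}

Let $\Gamma\subset\Z^m$ be a box with at most $2^\ell$ points on each side, where $\ell\ge2$. Let $f:\Gamma\to\Gamma$ be any map. A box $X$ is a {\em trap} if there are boxes $\Gamma=X_0\supseteq\dots\supseteq X_K=X$ with $f(X_{k-1})\subseteq X_k$ for $1\le k\le K$. Each $X_k$ is then itself a trap, and $f$ maps it into itself. Such chains are the standard tool for proving convergence of asynchronous iterations \cite{Ber}.

\begin{lemma}\label{lem:hit}
A point lying in every trap can be found deterministically with $\ell^{O(\log 2m)}$ bit operations and evaluations of $f$.
\end{lemma}

We need a way to guess the step sizes of a sequence. Given integers $y^0,\dots,y^{18\ell}$ from one side of $\Gamma$, define levels $j_t$ and radii $r_t=2^{j_t}-1$, starting with $j_0=0$. If $|y^{t+1}-y^t|>r_t$, step $t$ is {\em long} and $j_{t+1}=j_t+1$. Otherwise it is {\em short} and $j_{t+1}=\max(j_t-1,0)$. Let $\underline y^t$ and $\overline y^t$ be the minimum and maximum of the $y^s$ with $s>t$. Step $t$ {\em succeeds} if $[\underline y^t,\overline y^t]$ contains $y^t-r_t$ or $y^t+r_t$.

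\begin{lemma}\label{lem:guess}
At least a quarter of the $18\ell$ steps succeed.
\end{lemma}
\begin{proof}
Levels never exceed $\ell$, and a short step at level $0$ succeeds. Pair each long step at level $j$ with the next short step at level $j+1$. This pairs all short steps at positive levels and all but at most $\ell$ long steps.

Let $\Delta_t$ be the diameter of $\{y^s:s\ge t\}$, which is non-increasing in $t$. A failing long step at level $j$ has $\Delta_t-\Delta_{t+1}\ge2^j$. A failing short step at level $j+1$ has $\Delta_t<4\cdot2^j$. For a fixed $j<\ell$ the pairs occur one after another, so at most four of them consist of two failures. Hence at least $17\ell/2-4\ell=18\ell/4$ steps succeed.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hit}]
{\em Weights} are non-negative functions $\phi_i,\psi_i$ on the $i$-th side of $\Gamma$, with $\phi_i$ non-decreasing and $\psi_i$ non-increasing. A box $[a,b]$ is {\em light} if $\sum_i(\phi_i(a_i)+\psi_i(b_i))\le1$. A box that contains a light box is light. The weights have {\em strength $\beta$} on a box $Q=\prod_iQ_i$ if $\phi_i(v+1)\psi_i(v)\ge\beta$ whenever $v,v+1\in Q_i$.

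Given such weights, the procedure $\Hit(Q,\phi,\psi,\beta)$ returns a point of $Q$ that lies in every light trap meeting $Q$. The lemma is the case $Q=\Gamma$, $\phi_i=\psi_i=1/(2m)$ and $\beta=1/(4m^2)$.

\textbf{Base case}: If $\beta>1$, let $y_i$ be the largest $v\in Q_i$ with $\phi_i(v)\le1$, or $\min Q_i$ if there is none. Let $[a,b]$ be light and meet $Q$. Then $a_i\le y_i$ by maximality. If $b_i<y_i$, then $b_i,b_i+1\in Q_i$ and $\phi_i(b_i+1)\le1$. This forces $\psi_i(b_i)>1$, which is impossible. So we return $y$.

Otherwise let $\kappa=1/32$, $\eta=1/256$ and $\beta'=(1+1/512)\beta$. All recursive calls use strength $\beta'$. To verify this we use one fact. If $\gamma+\gamma'\ge2+\eta$, and both numbers lie in $[1-\kappa,1+\kappa+\eta]$ or both lie in $[1-\kappa-\eta,1+\kappa]$, then
\begin{equation}\label{gain}
\gamma\gamma'\ge1+\eta-\kappa(\kappa+\eta)\ge1+1/512 .
\end{equation}
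The procedure performs $3\ell$ rounds, each of which shrinks $Q$, and then one final call.

\textbf{A round}: Let $y^0$ be the midpoint of $Q$, rounded down. For $t=0,\dots,18\ell-1$, let $r_i^t$ be the radius determined by $y_i^0,\dots,y_i^t$, and define
\[
\mu_i^t(v)=1-\kappa+\kappa\mathbf 1_{v>y_i^t-r_i^t}+\eta\mathbf 1_{v>y_i^t}+\kappa\mathbf 1_{v>y_i^t+r_i^t},\qquad \nu_i^t(v)=2+\eta-\mu_i^t(v+1).
\]
The pointwise products $\phi\mu^t,\psi\nu^t$ are weights of strength $\beta'$, by \eqref{gain}. Let $y^{t+1}$ be the coordinatewise projection of $f(\Hit(Q,\phi\mu^t,\psi\nu^t,\beta'))$ onto $Q$. At the end put $y=y^{18\ell}$.

Let $\bar\mu_i$ and $\bar\nu_i$ be the averages over $t$ of $\mu_i^t(\underline y_i^t)$ and $\nu_i^t(\overline y_i^t)$. The sum of these two terms is at most $2+\eta$, and at most $2+\eta-\kappa$ if step $t$ succeeds in coordinate $i$. Lemma \ref{lem:guess} gives $\bar\mu_i+\bar\nu_i\le2-\eta$. By \eqref{gain} we may therefore call
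\[ y'=\Hit\big(Q,\ (2-\bar\mu)\phi,\ (2-\bar\nu)\psi,\ \beta'\big). \]
Replace $Q$ by the smallest box $Q'$ containing $y$ and $y'$. The weights $\phi,\psi$ stay the same. Record the numbers
\[
(\gamma_i,\gamma_i')=\begin{cases}(1,\ 2-\nu_i^0(y_i))&\text{if }y_i>y_i',\\ (2-\mu_i^0(y_i),\ 1)&\text{if }y_i\le y_i'.\end{cases}
\]

\textbf{Effect of a round}: Let $X=[a,b]$ be a light trap meeting $Q$, with chain $(X_k)$. We claim that $X$ meets $Q'$ and that
\begin{equation}\label{faces}
\sum_{i:\,a_i>\min Q_i'}\gamma_i\phi_i(a_i)+\sum_{i:\,b_i<\max Q_i'}\gamma_i'\psi_i(b_i)\le1 .
\end{equation}
If $y\in X$, the first sum involves only coordinates with $y_i>y_i'$, and the second only those with $y_i<y_i'$. All multipliers in \eqref{faces} are then $1$, and the claim holds.

Suppose $y\notin X$. Projection onto $Q$ preserves membership in each $X_k$, since $X_k$ meets $Q$. We have $\mu_i^t(v)\le1$ for $v\le y_i^t$, and $\nu_i^t(v)\le1$ for $v\ge y_i^t$. So if $y^t\in X_k$, then $X_k$ is light for the weights of step $t$, and $y^{t+1}\in X_k$. Thus the sequence never leaves a box of the chain once it has entered it.

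It follows that $X$ is not light in any step $t$, as otherwise $y^{t+1}$ and hence $y$ would lie in $X$. Let $X_k$ be the first box of the chain that is not light in step $t$. Then $k\ge1$ and the recursive call returns a point of $X_{k-1}$. So $y^s\in X_k$ for all $s>t$. The box $X_k$ thus contains both $X$ and $[\underline y^t,\overline y^t]$, and by monotonicity of the weights and multipliers,
\begin{equation}\label{heavy}
\sum_i\Big(\mu_i^t(\underline y_i^t)\,\phi_i(a_i)+\nu_i^t(\overline y_i^t)\,\psi_i(b_i)\Big)>1 .
\end{equation}
Average \eqref{heavy} over $t$ and subtract it from $2\sum_i(\phi_i(a_i)+\psi_i(b_i))\le2$. This shows that $X$ is light in the call that defines $y'$, so $y'\in X$. The same subtraction for $t=0$ alone, with $\underline y^0\le y\le\overline y^0$, gives
\[ \sum_i\Big((2-\mu_i^0(y_i))\,\phi_i(a_i)+(2-\nu_i^0(y_i))\,\psi_i(b_i)\Big)<1 . \]
As $y'\in X$, the first sum in \eqref{faces} now involves only coordinates with $y_i<y_i'$, and the second only those with $y_i>y_i'$. So \eqref{faces} follows.

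\textbf{The final call}: Let $Q$ be the box after $3\ell$ rounds, and let $\bar\gamma_i,\bar\gamma_i'$ be the averages of the recorded numbers. Return the result of $\Hit$ on $Q$ with strength $\beta'$ and weights
\[ \bar\gamma_i\,\phi_i(v)\,\mathbf 1_{v>\min Q_i},\qquad \bar\gamma_i'\,\psi_i(v)\,\mathbf 1_{v<\max Q_i}. \]
The trap $X$ meets $Q$, and averaging \eqref{faces} shows that it is light for these weights.

It remains to check the strength. In each round $\gamma_i+\gamma_i'$ is either $2+\kappa$ or $2-\kappa-\eta$. The second value occurs only if $y_i'<y_i<y_i^0$ or $y_i^0<y_i\le y_i'$. In that case the number of points of $Q_i$ is at least halved, so it occurs in at most $\ell$ rounds. Hence $\bar\gamma_i+\bar\gamma_i'\ge2+(\kappa-\eta)/3\ge2+\eta$, and \eqref{gain} applies.

\textbf{Running time}: Each call makes $O(\ell^2)$ recursive calls, and the depth is $O(\log2m)$. Every weight function is a step function with $O(\log2m)$ pieces, whose values have $O(\log2m\log\ell)$ bits. The work inside one call is polynomial in $m$ and $\ell$.
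\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:alg}:}
Let $f$ be a monotone map of a box $\Gamma=[a,b]$ into itself. The boxes $[f^k(a),f^k(b)]$ are traps. So the point $y$ of Lemma \ref{lem:hit} lies between the least and the greatest fixed point of $f$.

Let $f^+(v)$ be the coordinatewise minimum of $f(q)$ over the queried points $q\ge v$, or $b$ if there are none. The map $f^+$ is monotone, is at least $f$, and agrees with $f$ on all queries. The algorithm would therefore return $y$ on $f^+$ as well. So the least fixed point $u$ of $f^+$ satisfies $u\le y$ and $f(u)\le u$. Each coordinate of $f^+$ takes at most one more value than there were queries, so iterating $f^+$ from $a$ finds $u$ within the time bound of Lemma \ref{lem:hit}. Symmetrically we find $u'\ge y$ with $f(u')\ge u'$.

Now $f$ maps each of $[a,u]$ and $[u',b]$ into itself. In any chosen coordinate of positive width, one of these boxes has at most half the width of $\Gamma$, and we continue with that box. After at most $m\ell$ repetitions a single point remains, and it is a fixed point. For the price grid we may take $\ell=O(1+\log\frac{B+m}{\sigma\epsilon})$. \qed

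\section{Hard lines from obfuscation}\label{app:crypto}

We prove Corollary \ref{cor:hard}. The line and the hybrid argument are those of Bitansky, Paneth and Rosen \cite{BPR}, with the line cut at the satisfying assignments of a formula.

The assumption provides two polynomial time primitives with security parameter $k$. The first is an obfuscator, which preserves the function of a circuit and makes any two equivalent circuits of equal size indistinguishable. The second is an injective map $G:\{0,1\}^k\to\{0,1\}^{2k}$ whose output on a uniform input is indistinguishable from uniform. Subexponential security means that, for some constant $c>0$, circuits of size $2^{k^c}$ distinguish with advantage at most $2^{-k^c}$.

The standard tree construction turns $G$ into a subexponentially secure puncturable pseudorandom function $F$ with $k$-bit values (see \cite{SW}). That is, for each input $i$ there is a punctured key that evaluates $F$ at all other inputs, and given this key, $F(i)$ is indistinguishable from uniform.

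Let $\varphi$ be a 3CNF formula on $n$ variables. Put $T=2^n$ and identify assignments with integers in $[0,T)$. Choose $k=n^{O(1)}$, with $k\ge n+5$, so that circuits of size $2^{n^2}$ have advantage at most $2^{-n-5}$ against all three primitives. Let $P(i,s)$ be the following circuit, for $0\le i\le T$.
\begin{itemize}
\item If $G(s)\ne G(F(i))$, reject.
\item Otherwise accept. Output $F(i+1)$ if $i<T$ and $i$ does not satisfy $\varphi$, and output $0$ in the remaining cases.
\end{itemize}
Obfuscate $P$, padding it and all circuits below to a common size. Let $V$ and $S$ be the decision and the output of the obfuscated circuit, and let $v_0=F(0)$. The size is $\lambda=n^{O(1)}$.

The construction of Theorem \ref{thm:main} is defined for arbitrary circuits $S$ and $V$, and it gives an input of length $N=2^{O(\sqrt n)}$. Run the supposed equilibrium algorithm on it and compute the list. Answer ``unsatisfiable'' exactly when the list contains a pair $(T,s)$ accepted by $V$. This test takes time $2^{O(\sqrt n)}$ if the algorithm is polynomial, and time $2^{o(n)}$ if it runs in time $N^{o(\log N)}$.

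If $\varphi$ is unsatisfiable, we have a line with $v_i=F(i)$. It has no forgeries because $G$ is injective. So the test answers correctly whenever the algorithm succeeds, which happens with probability at least $2/3$.

Suppose that $u$ satisfies $\varphi$. For $u\le j\le T$, let $P_j$ be $P$ modified to reject whenever $u<i\le j$. Thus $P_u=P$. For $j<T$, the circuit $P_j$ does not use $F(j+1)$ at index $j$, so it uses this value only through the string $y=G(F(j+1))$. We pass from $P_j$ to $P_{j+1}$ in four steps.
\begin{enumerate}
\item Store $y$ in the circuit and puncture the key at $j+1$. The function is unchanged, and $v_0$ can still be computed.
\item Replace $y$ by the image under $G$ of a uniform string.
\item Replace $y$ by a uniform string of length $2k$.
\item Except with probability $2^{-k}$, this string is outside the range of $G$. The circuit is then equivalent to $P_{j+1}$, and we replace it by $P_{j+1}$.
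\end{enumerate}
Together these steps change the probability of answering ``unsatisfiable'' by at most $5\cdot2^{-n-5}$. The circuit $P_T$ accepts nothing at index $T$, so for it this probability is zero. For $P$ it is therefore at most $5T\cdot2^{-n-5}<1/3$. Hence the test decides 3SAT with bounded error.

For monotone min-max systems, use the system of Lemma \ref{lem:mono} in place of the market and apply Lemma \ref{lem:tree}. \qed

\end{document}
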